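\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setenumerate[1]{label=$(\alph*)$,leftmargin=*}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\let\leq\leqslant
\let\geq\geqslant
\newcommand{\pv}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\OmS}{\overline\Omega_A\mathsf S}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\clA}{\mathrm{cl}_{\mathsf A}}
\newcommand{\PSPACE}{\textsc{Pspace}}

\begin{document}

\title{Complete tameness of the pseudovariety\\ of aperiodic semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the solution of the word problem for $\omega$-terms over finite
aperiodic semigroups to equations with unknowns. If a finite system of
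$\omega$-term equations with rational constraints has a solution modulo the
pseudovariety \pv A of these semigroups, then it has a solution in
$\omega$-terms, for which the equations can be derived by McCammond's rules.
Thus \pv A is completely tame. We also show that deciding whether such a
system has a solution is \PSPACE-complete.
\end{abstract}

\section{Introduction}

The expressions built from letters by multiplication and by a unary operation,
the $\omega$-power, are called $\omega$-terms. They are evaluated in a finite
semigroup by taking $s^\omega$ to be the idempotent power of $s$.
McCammond~\cite{McC} showed how to decide whether two $\omega$-terms agree on
the pseudovariety \pv A of finite aperiodic semigroups: they do so exactly when
five simple rules transform them into the same normal form. Almeida, Costa and
Zeitoun~\cite{ACZ} proved this again by means of star-free languages attached
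to normal forms. A different algorithm is due to Huschenbett and
Kufleitner~\cite{HK}, and van Gool and Steinberg~\cite{GS1} justified it by
model theory.

This word problem is one half of \emph{tameness}, a notion of Almeida and
Steinberg~\cite{AS}. The other half, \emph{reducibility}, asks that a system of
equations with rational constraints be solvable in terms whenever it is
solvable in pseudowords. Tameness refers to the systems associated with finite
graphs, and \emph{complete} tameness to all finite systems. The latter is
known, for instance, for $\mathcal R$-trivial semigroups~\cite{ACZR}.

For \pv A, tameness was announced by Rhodes (see~\cite{Asurvey}). It is
recorded in~\cite{ACZ} that no proof had been published, and we know of none
since. The results we know concern systems of particular shapes.
Henckell~\cite{Hen} decided the systems $x_1=\dots=x_n$, which describe
pointlike sets. Place and Zeitoun~\cite{PZ} gave an inductive proof and an
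exponential time algorithm. Idempotent pointlike sets and stable pairs are
treated in~\cite{HRS}. Reducibility for $x_1=\dots=x_n$ and for
$x_1=\dots=x_n=x_n^2$ is proved in~\cite{ACZP}.

\subsection*{Contributions}
We prove that \pv A is completely tame. More precisely, every solvable system
has a solution in $\omega$-terms for which the equations follow from
McCammond's rules (Theorem~\ref{t:main}). The case of no unknowns gives the
completeness of these rules and the decidability of the word problem. Neither
of these facts, nor any normal form, is used in the proof. We then show that
solvability is \PSPACE-complete (Theorem~\ref{t:pspace}). For the single
equation $x=y$, this lowers to polynomial space the bound of~\cite{PZ} for
separating regular languages by first-order formulas.

Our induction extends the one used for pointlike sets in~\cite{PZ}, which
follows Krohn--Rhodes and Wilke, and which was put in algebraic form
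in~\cite{GS2}. To make it work for equations, we split a whole system into two
systems, we add a parameter that accounts for the $\omega$-powers, and we solve
the base case with an absorbing $\omega$-term. The algorithm adapts Je\.z's
recompression~\cite{Jez,DJP} to pseudowords. Its completeness depends on the
reducibility theorem.

Section~\ref{s:prelim} fixes notation, and Section~\ref{s:labels} introduces
the form of constraints needed for the induction. The base case occupies
Section~\ref{s:absorb}. The main theorem and its consequences are presented in
Section~\ref{s:main}, and the induction is carried out in
Section~\ref{s:proof}. Section~\ref{s:pspace} deals with complexity.

\section{Preliminaries}\label{s:prelim}

All alphabets are finite. Background on profinite semigroups may be found
in~\cite{Aprof}, and the facts recalled below on the aperiodic case
in~\cite{GS1}.

\subsection{Pseudowords}

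Let $\OmS$ be the free profinite semigroup on $A$, and let $F_A$ be the free
pro-aperiodic monoid on $A$. We call the elements of $F_A$ \emph{pseudowords}.
The monoid $F_A$ is compact and metrizable, and $A^*$ is a dense set of
isolated points. The clopen subsets of $F_A$ are the closures of the star-free
languages, which are also the first-order definable languages. For every
$u\in F_A$, the sequence $u^n$ converges to $u^\omega$. The closures of
$L\subseteq A^+$ in $\OmS$ and in $F_A$ are written $\cl(L)$ and $\clA(L)$. The
natural projection maps the former onto the latter.

A pseudoword other than $1$ has a first and a last letter, which depend
continuously on it. Letters can be cancelled: if $au=av$ or $ua=va$ with
$a\in A$, then $u=v$. The pseudowords outside $A^*$ are called
\emph{infinite}, and form an ideal. The finite prefixes of an infinite
pseudoword $w$ determine a right infinite word $\xi(w)$, and
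\[
 \xi(uw)=u\,\xi(w),\qquad \xi(wv)=\xi(w)\qquad(u\in A^*,\ v\in F_A).
\]
The dual statements hold for suffixes.

\subsection{McCammond's rules}

These are the following identities, where $k\geq1$:
\[
 (x^\omega)^\omega=(x^k)^\omega=x^\omega x^\omega=x^\omega x=xx^\omega=x^\omega,
 \qquad (xy)^\omega x=x(yx)^\omega .
\]
They imply
\begin{equation}\label{e:shift}
 (xy)^\omega=x(yx)^\omega y.
\end{equation}
Let $W_A$ be the set of $\omega$-terms over $A$ modulo the congruence generated
by the rules, together with an identity element $1=1^\omega$, represented by the
empty term. The rules hold in $W_A$, and every map $C\to W_A$ extends to a
homomorphism $W_C\to W_A$ preserving $\omega$-powers. They also hold in $F_A$,
so there is a natural homomorphism $\epsilon:W_A\to F_A$. The elements of its
image are the \emph{$\omega$-words}.

\subsection{Systems of equations}

A \emph{system} $\Sigma$ over $A$ consists of a finite set $X$ of unknowns and
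finitely many equations between $\omega$-terms over $A\cup X$. A
\emph{solution} in $F_A$, or in $W_A$, is an assignment of values to the
unknowns under which the equations hold, the letters of $A$ standing for
themselves.

\emph{Rational constraints} are rational languages $L_x\subseteq A^+$
($x\in X$). A \emph{solution modulo \pv A} of the constrained system assigns to
each $x$ an element of $\cl(L_x)$, in such a way that the projections form a
solution in $F_A$. One exists if and only if there is a solution $\delta$ in
$F_A$ with $\delta(x)\in\clA(L_x)$ for all $x$.

\emph{Complete $\omega$-reducibility} of \pv A means that every constrained
system with a solution modulo \pv A has one given by $\omega$-terms. As \pv A
is recursively enumerable, \emph{complete $\omega$-tameness} means that, in
addition, the word problem is decidable~\cite{AS,ACZR}. These properties imply
their analogues for the signature $\kappa$, which has $x^{\omega-1}$ in place
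of $x^\omega$. Indeed, $x^\omega=xx^{\omega-1}$ is a $\kappa$-term, and \pv A
satisfies $x^{\omega-1}=x^\omega$.

\section{Labellings}\label{s:labels}

For a finite semigroup $S$, let $S^I$ be obtained by adjoining a new
identity~$1$. The subsets of $S^I$ form a finite monoid. For $T\subseteq S^I$,
put
\[
 T^\sharp=\{s: s\in T^n\text{ for infinitely many }n\}.
\]
Then $T^\omega\subseteq T^\sharp$. If $s=s_1\cdots s_n$ with $s_i\in T$ and
$n>|S|$, then
\begin{equation}\label{e:pigeon}
 s_1\cdots s_i=s_1\cdots s_j\quad\text{for some }0\leq i<j\leq n,
\end{equation}
so that $s\in T^\sharp$. Hence $T^\sharp=\bigcup_{n\geq N}T^n$ for every
$N>|S|$. In particular, $T^\sharp$ is idempotent.

\begin{Def}
A \emph{labelling} of $A$ in $S$ is a map $\tau$ from $A$ to the nonempty
subsets of $S$. It extends to words and $\omega$-terms by evaluation in the
monoid of subsets of $S^I$. We put
\begin{align*}
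 \hat\tau(w)&=\{s\in S^I: w\text{ is a limit of words $u$ with }s\in\tau(u)\}
   &&(w\in F_A),\\
 \check\tau(w)&=\textstyle\bigcup\{\tau(t): t\text{ is a term representing }w\}
   &&(w\in W_A).
\end{align*}
\end{Def}

The set $\hat\tau(w)$ is nonempty, and $\{w:s\in\hat\tau(w)\}$ is closed for
each $s$. For a word $u$ we have $\hat\tau(u)=\tau(u)\subseteq\check\tau(u)$,
and for a letter $a$ we have $\hat\tau(a^\omega)=\tau(a)^\sharp$.

\begin{Lemma}\label{l:labels}
Let $\tau$ and $\rho$ be labellings of $A$ and $C$ in $S$.
\begin{enumerate}
\item We have $\hat\tau(u)\hat\tau(v)\subseteq\hat\tau(uv)$ and
 $\hat\tau(u)^\sharp\subseteq\hat\tau(u^\omega)$, and likewise for
 $\check\tau$.
\item If $\sigma:F_C\to F_A$ is a continuous homomorphism with
 $\rho(c)\subseteq\hat\tau(\sigma(c))$ for all $c\in C$, then
 $\hat\rho(w)\subseteq\hat\tau(\sigma(w))$ for all $w$. The same holds for
 $\check\rho$, $\check\tau$ and a homomorphism $W_C\to W_A$ preserving
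 $\omega$-powers.
\item For $w\in W_A$, we have $\check\tau(w)\subseteq\hat\tau(\epsilon(w))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In $(a)$, the statements on products are clear. An element of
$\hat\tau(u)^\sharp$ lies in $\hat\tau(u^n)$ for infinitely many $n$, hence in
$\hat\tau(u^\omega)$. For $\check\tau$ we argue as in~\cite{ACZP}. Write
$s\in\check\tau(u)^\sharp$ as $s_1\cdots s_n$, where $n>|S|$, $s_i\in\tau(t_i)$,
and every $t_i$ represents $u$. With $i,j$ as in~\eqref{e:pigeon}, the term
\[
 t=t_1\cdots t_i\,(t_{i+1}\cdots t_j)^\omega\,t_{j+1}\cdots t_n
\]
represents $u^\omega$, and $s\in\tau(t)$.

The first part of $(b)$ holds for words by $(a)$, and passes to limits. The
second part and $(c)$ follow from $(a)$ by induction on terms, since
$T^\omega\subseteq T^\sharp$.
\end{proof}

\begin{Def}
An \emph{instance} is a triple $(\Sigma,\delta,\tau)$, where $\Sigma$ is a
system over $A$, $\delta$ is a solution in $F_A$, and $\tau$ is a labelling of
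$A$ in a finite semigroup $S$. A \emph{reduction} of the instance is a solution
$\gamma$ in $W_A$ such that
\[
 \hat\tau(\delta(x))\subseteq\check\tau(\gamma(x))\qquad\text{for all }x\in X.
\]
Each occurrence of a subterm $\alpha^\omega$ in $\Sigma$ has a \emph{base},
namely the value of $\alpha$ under $\delta$. The \emph{weight} of the instance
is the pair $(k,\ell)$, where $k$ counts the occurrences with infinite base, and
$\ell$ is the sum of the lengths of the bases of the other occurrences.
\end{Def}

Tuples of integers are compared lexicographically. Introducing an unknown for
each occurrence of a subterm does not change the weight. We may therefore
assume, whenever convenient, that $\Sigma$ is \emph{elementary}, meaning that
its equations have the forms
\[
 x=1,\qquad x=a\ \ (a\in A),\qquad x=yz,\qquad x=y^\omega .
\]

\section{An absorption result}\label{s:absorb}

Say that a labelling $\tau$ is \emph{homogeneous} if $\bigcup_a\tau(a)$
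generates $S$, and $\tau(a)S^I=S=S^I\tau(a)$ for every $a\in A$. The purpose of
this section is the following result.

\begin{Prop}\label{p:base}
An instance of weight $(k,0)$ with a homogeneous labelling has a reduction.
\end{Prop}

The first lemma is adapted from the base case of the proofs of Henckell's
theorem in~\cite{PZ,GS2}.

\begin{Lemma}\label{l:full}
If $\tau$ is homogeneous, there is $e\in W_A$ such that
$\hat\tau(w)\subseteq\check\tau(peq)$ for all infinite $w\in F_A$ and all
$p,q\in W_A$.
\end{Lemma}

\begin{proof}
Let $S_\infty$ be the eventual value of the decreasing sequence $(S^j)_j$. It
contains $\hat\tau(w)$ for every infinite $w$. Let $\mathcal U$ be the finite
semigroup $\tau(A^+)$, whose union is $S$. For a letter $a$ and $j\geq1$ we
have $\tau(a)S^j=\tau(a)S^IS^j=S^{j+1}$, and dually. Hence
\begin{equation}\label{e:stable}
 TS_\infty=S_\infty=S_\infty T\qquad(T\in\mathcal U).
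\end{equation}

Let $E$ be an idempotent in the minimal ideal of $\mathcal U$. Then
$\mathcal G=E\,\mathcal UE$ is a group, and its union $ESE$ contains $S_\infty$
by~\eqref{e:stable}. Choose nonempty words $v_1,\dots,v_r$ whose images under
$\tau$ list $\mathcal G$, and put $e=v_1^\omega\cdots v_r^\omega$. Both $E$ and
$\tau(v_i)$ are contained in $\tau(v_i)^\sharp\subseteq\check\tau(v_i^\omega)$.
So $\check\tau(e)$ contains $E\cdots E\,\tau(v_i)\,E\cdots E=\tau(v_i)$ for each
$i$, and therefore contains $S_\infty$. The value of any term under $\tau$ is
$\{1\}$ or lies in $\mathcal U$. By~\eqref{e:stable} again,
$\check\tau(peq)\supseteq S_\infty$.
\end{proof}

\begin{Lemma}\label{l:absorb}
Given $e\in W_A$ and a finite set $Z\subseteq W_A$, there is $g\in W_AeW_A$ such
that $(gz)^\omega g=g=gzg$ for all $z\in Z$.
\end{Lemma}

\begin{proof}
The first equality implies the second, by multiplying on the left by $gz$. For
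$Z=\emptyset$, take $g=e$. Suppose that $h$ works for $Z$, and let $z$ be a
further element. Put $f=(hz)^\omega$ and $g=fh$. Then $gz=f$, so
$(gz)^\omega g=g$. For $z'\in Z$ we have $hz'f=hz'hzf=hzf=f$, whence
\[
 (gz')^\omega g=(f\,hz')^\omega fh=f(hz'f)^\omega h=fh=g.\qedhere
\]
\end{proof}

The last ingredient is a familiar argument on prefixes; compare~\cite{AZ}.

\begin{Lemma}\label{l:prefix}
For a finite set $\Xi$ of right infinite words, there is a map
$\pi:\Xi\to W_A$ such that $\pi(\eta)=u\,\pi(\eta')$ whenever
$\eta,\eta'\in\Xi$, $u\in A^*$ and $\eta=u\eta'$.
\end{Lemma}

\begin{proof}
Having a common infinite suffix is an equivalence relation, and we may assume
that $\Xi$ is a single class. If its members are not ultimately periodic, choose
a suffix $\zeta$ common to all of them. Each is $p\zeta$ for a unique word $p$,
and we put $\pi(p\zeta)=p$. Otherwise there is a primitive word $q$ such that
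each member has the form $pqqq\cdots$, and we map it to $pq^\omega$. This is well
defined: of two possible choices for $p$, the longer is the shorter followed by
a power of $q$. In both cases the required property is immediate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:base}]
Let $\Sigma$ be elementary, and call an unknown finite or infinite according to
its value under $\delta$. For infinite $x$, put $p_x=\pi(\xi(\delta(x)))$, where
$\pi$ is given by Lemma~\ref{l:prefix}, and define $q_x$ dually from the
suffixes of $\delta(x)$. Take $e$ from Lemma~\ref{l:full}, and take $g$ from
Lemma~\ref{l:absorb} for the set of all products $q_yp_z$. Define
\[
 \gamma(x)=\begin{cases}\delta(x)&\text{if $x$ is finite,}\\
 p_x\,g\,q_x&\text{if $x$ is infinite.}\end{cases}
\]
By Lemma~\ref{l:full}, $\hat\tau(\delta(x))\subseteq\check\tau(\gamma(x))$ for
every $x$. The equations in which all unknowns are finite remain true; note
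that a finite base is empty.

Consider an equation $x=yz$. If $y$ is finite and $z$ is infinite, then
$p_x=\delta(y)p_z$ and $q_x=q_z$, so $\gamma$ satisfies it. The opposite case is
dual. If both are infinite, then $p_x=p_y$, $q_x=q_z$, and
\[
 \gamma(y)\gamma(z)=p_y\,g(q_yp_z)g\,q_z=p_ygq_z=\gamma(x).
\]
Finally, for an equation $x=y^\omega$ with $y$ infinite, we have $p_x=p_y$ and
$q_x=q_y$. By~\eqref{e:shift},
$\gamma(y)^\omega=p_y(gq_yp_y)^\omega gq_y=p_ygq_y=\gamma(x)$.
\end{proof}

\section{Systems of equations over \pv A}\label{s:main}

The following statement is proved in the next section.

\begin{Thm}\label{t:reduction}
Every instance has a reduction.
\end{Thm}

Our main result is its translation in terms of rational constraints.

\begin{Thm}\label{t:main}
Let $\Sigma$ be a finite system of $\omega$-term equations with rational
constraints $L_x$, which has a solution modulo \pv A. Then there are
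$\omega$-terms $t_x$ over $A$ such that:
\begin{enumerate}
\item the value of $t_x$ in $\OmS$ belongs to $\cl(L_x)$;
\item after substituting $t_x$ for each $x$, every equation of $\Sigma$ can be
 derived by McCammond's rules.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $\varphi:\OmS\to S$ be a continuous homomorphism to a finite semigroup
recognizing all the $L_x$, and put $\tau(a)=\{\varphi(a)\}$. Let $\delta$ be a
solution in $F_A$ with $\delta(x)\in\clA(L_x)$, and let $\gamma$ be a reduction
of $(\Sigma,\delta,\tau)$. As $\varphi(L_x)$ is finite, one of its elements
$s_x$ lies in $\hat\tau(\delta(x))$, and so in $\check\tau(\gamma(x))$. Thus
$\gamma(x)$ is represented by a term $t_x$ with $\varphi(t_x)=s_x$. This gives
$(a)$, since $\cl(L_x)=\varphi^{-1}(\varphi(L_x))$. Statement $(b)$ says that
$\gamma$ is a solution in $W_A$.
\end{proof}

Taking no unknowns, we recover the solution of the word problem.

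\begin{Cor}[McCammond~\cite{McC}]\label{c:wp}
Two $\omega$-terms agree on \pv A if and only if their equality can be derived
by McCammond's rules. The word problem for $\omega$-terms over \pv A is
decidable.
\end{Cor}

\begin{proof}
The first statement follows from Theorem~\ref{t:main} with $X=\emptyset$. For
the second, search in parallel for a derivation and for a finite aperiodic
semigroup that distinguishes the terms.
\end{proof}

Theorem~\ref{t:main} and Corollary~\ref{c:wp} together give the announced
result.

\begin{Cor}
The pseudovariety \pv A is completely $\omega$-tame and completely
$\kappa$-tame. In particular, it is tame.\qed
\end{Cor}

Inequations may be added to the reducibility statement.

\begin{Cor}
Among the solutions $\delta$ in $F_A$ of a system which satisfy
$\delta(x)\in\clA(L_x)$ for all $x$, those given by $\omega$-words are dense.
Hence a finite system of equations and inequations with such constraints is
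solvable in $F_A$ if and only if it is solvable in $\omega$-words.
\end{Cor}

\begin{proof}
If $N_x$ is a clopen neighbourhood of $\delta(x)$, then $L_x\cap N_x$ is
rational, and its closure contains $\delta(x)$ and lies in $N_x$. Apply
Theorem~\ref{t:main} to these constraints. For the last statement, note that
inequations define open sets.
\end{proof}

\section{Existence of reductions}\label{s:proof}

We now prove Theorem~\ref{t:reduction}. The induction step cuts a solution at
the occurrences of one letter. The factors between the cuts must be replaced by
finitely many representatives, which the next lemma provides.

\begin{Lemma}\label{l:repr}
Let $\tau$ be a labelling of $B$, and let $J\subseteq F_B$ be finite. There are
a finite set $C\subseteq F_B$ and a continuous map $\theta:F_B\to C$ such that
$\theta(c)=c$ for $c\in J$, and $\tau(u)\subseteq\hat\tau(\theta(u))$ for
$u\in B^*$.
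\end{Lemma}

\begin{proof}
Each $w\in F_B$ has a clopen neighbourhood $N_w$ which avoids $J\setminus\{w\}$
and also avoids the closed sets $\{v:s\in\hat\tau(v)\}$ with
$s\notin\hat\tau(w)$. Take a finite subcover $N_{c_1},\dots,N_{c_r}$, and let
$\theta(v)$ be the first $c_i$ with $v\in N_{c_i}$. An element $c$ of $J$ lies
in no $N_w$ other than $N_c$, so $\theta(c)=c$.
\end{proof}

\begin{Prop}\label{p:split}
Let $\mathcal I=(\Sigma,\delta,\tau)$ be an instance over $A$, labelled in $S$.
Let $a\in A$ and $B=A\setminus\{a\}$. There are an instance $\mathcal I_0$ over
$B$, labelled in $S$, and an instance $\mathcal I_1$ over some alphabet,
labelled in the subsemigroup $\tau(a)S^I$, such that:
\begin{enumerate}
\item neither weight exceeds that of $\mathcal I$;
\item the weight of $\mathcal I_1$ is less than that of $\mathcal I$ if some
 finite base of $\mathcal I$ contains a letter other than $a$;
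\item if $\mathcal I_0$ and $\mathcal I_1$ have reductions, so does
 $\mathcal I$.
\end{enumerate}
\end{Prop}

\begin{proof}
We assume that $\Sigma$ is elementary.

\emph{Cutting pseudowords.} Let $\theta$ be a continuous map from $F_B$ to a
finite subset $C$ of $F_B$. We also use $C$ as an alphabet, and write $[c]$ for
$c$ viewed as a letter. On the disjoint union
$R=F_B\uplus(F_B\times F_C\times F_B)$, extend the product of $F_B$ by
\begin{gather*}
 u\,(h,m,t)=(uh,m,t),\qquad (h,m,t)\,u=(h,m,tu),\\
 (h,m,t)(h',m',t')=(h,\;m\,[\theta(th')]\,m',\;t').
\end{gather*}
This is a compact zero-dimensional topological monoid, hence a profinite monoid
(see~\cite{Aprof}). The sequence of powers of every element converges, so $R$ is
pro-aperiodic, and
\[
 (h,m,t)^\omega=\bigl(h,\;(m\,[\theta(th)])^\omega m,\;t\bigr).
\]
Let $\Theta:F_A\to R$ be the continuous homomorphism that fixes the letters of
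$B$ and sends $a$ to $(1,1,1)$. For $n\geq1$ and $u_i\in B^*$,
\begin{equation}\label{e:Theta}
 \Theta(u_0au_1\cdots au_n)=
 \bigl(u_0,\;[\theta(u_1)]\cdots[\theta(u_{n-1})],\;u_n\bigr).
\end{equation}

Give the unknown $x$ \emph{type} 0 if $\Theta(\delta(x))\in F_B$, and let
$\delta_0(x)$ be this element. Otherwise give it type 1, introduce new unknowns
$h_x,m_x,t_x$, and write
\[
 \Theta(\delta(x))=\bigl(\delta_0(h_x),\delta_1(m_x),\delta_0(t_x)\bigr).
\]
By~\eqref{e:Theta} and continuity, the types and the values of $\delta_0$ do not
depend on $\theta$. We may therefore choose $C$ and $\theta$ by
Lemma~\ref{l:repr}, for the restriction $\tau_0$ of $\tau$ to $B$ and the set
$J$ of all products $\delta_0(t_y)\delta_0(h_z)$ with $y,z$ of type 1.

Label $C$ by $\rho([c])=\tau(a)\hat\tau_0(c)\subseteq\tau(a)S^I$. We claim that
$\hat\tau(\delta(x))\subseteq\hat\tau_0(\delta_0(x))$ for $x$ of type 0, and
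that, for $x$ of type 1,
\begin{equation}\label{e:values}
 \hat\tau(\delta(x))\subseteq
 \hat\tau_0(\delta_0(h_x))\;\hat\rho(\delta_1(m_x))\;\tau(a)\;
 \hat\tau_0(\delta_0(t_x)).
\end{equation}
Indeed, let $w_i$ be words converging to $\delta(x)$, with $s\in\tau(w_i)$. Then
$\Theta(w_i)\to\Theta(\delta(x))$. For type 0, almost all $w_i$ lie in $B^*$,
and the claim follows. For type 1, almost all $\Theta(w_i)$ are triples
$(h_i,m_i,t_i)$, and $s\in\tau(h_i)\rho(m_i)\tau(a)\tau(t_i)$ by~\eqref{e:Theta}
and the choice of $\theta$. Along a subsequence, the same four factors of $s$
can be used, which gives~\eqref{e:values}.

\emph{The two systems.} The unknowns of $\Sigma_0$ are those of type 0, the
$h_x$ and $t_x$, and an unknown $v_c$ for each $c\in C$, with
$\delta_0(v_c)=c$. The unknowns of $\Sigma_1$ are the $m_x$. Equations of
$\Sigma$ involving only unknowns of type 0 are copied into $\Sigma_0$. The
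others contribute as follows.
\[
\begin{array}{l|c|l|l}
 \Sigma&\text{types of }y,z&\Sigma_0&\Sigma_1\\ \hline
 x=a& &h_x=1,\ t_x=1&m_x=1\\
 x=yz&0,1&h_x=yh_z,\ t_x=t_z&m_x=m_z\\
 x=yz&1,0&h_x=h_y,\ t_x=t_yz&m_x=m_y\\
 x=yz&1,1&h_x=h_y,\ t_x=t_z,\ v_c=t_yh_z&m_x=m_y[c]m_z\\
 x=y^\omega&1&h_x=h_y,\ t_x=t_y,\ v_c=t_yh_y&m_x=(m_y[c])^\omega m_y
\end{array}
\]
In the last two rows, $c\in J$ is the value under $\delta_0$ of $t_yh_z$,
respectively of $t_yh_y$. Since $\theta$ fixes $J$, the formulas for the
operations of $R$ show that $\delta_0$ solves $\Sigma_0$ and $\delta_1$ solves
$\Sigma_1$. Put $\mathcal I_0=(\Sigma_0,\delta_0,\tau_0)$ and
$\mathcal I_1=(\Sigma_1,\delta_1,\rho)$.

Each $\omega$-power of $\Sigma$ gives exactly one $\omega$-power, in one of the
two systems. A finite base without $a$ goes unchanged to $\mathcal I_0$. A
finite base with $n\geq1$ occurrences of $a$ becomes a base of length $n$ in
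$\mathcal I_1$. Thus, in each new instance, either there are fewer infinite
bases than in $\mathcal I$, or there are equally many and all the finite bases
come from finite bases. This proves $(a)$ and $(b)$.

\emph{Assembling the reductions.} Let $\gamma_0$ and $\gamma_1$ be reductions
of $\mathcal I_0$ and $\mathcal I_1$. We use the natural map $W_B\to W_A$
without mention. Define $\sigma:W_C\to W_A$ by $\sigma([c])=a\,\gamma_0(v_c)$.
Put $\gamma(x)=\gamma_0(x)$ for type 0, and
\[
 \gamma(x)=\gamma_0(h_x)\;\sigma(\gamma_1(m_x))\;a\;\gamma_0(t_x)
\]
for type 1. The equations copied into $\Sigma_0$ and those of the first three
rows are clearly satisfied by $\gamma$. So are those of the fourth row, since
$a\gamma_0(t_y)\gamma_0(h_z)=\sigma([c])$. For the last row, write
$\gamma(y)=hMat$, where $M=\sigma(\gamma_1(m_y))$. Then $ath=\sigma([c])$,
and~\eqref{e:shift} gives
\[
 \gamma(y)^\omega=h\,(Math)^\omega Mat
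 =h\,\sigma\bigl((\gamma_1(m_y)[c])^\omega\gamma_1(m_y)\bigr)\,at=\gamma(x).
\]

It remains to compare labels. For $c\in C$ we have
\[
 \rho([c])=\tau(a)\hat\tau_0(\delta_0(v_c))
 \subseteq\tau(a)\check\tau(\gamma_0(v_c))\subseteq\check\tau(\sigma([c])).
\]
By Lemma~\ref{l:labels}$(b)$, it follows that
\[
 \hat\rho(\delta_1(m_x))\subseteq\check\rho(\gamma_1(m_x))
 \subseteq\check\tau(\sigma(\gamma_1(m_x))).
\]
Now~\eqref{e:values} and Lemma~\ref{l:labels}$(a)$ yield
$\hat\tau(\delta(x))\subseteq\check\tau(\gamma(x))$ for type 1. For type 0, this
follows from $\hat\tau(\delta(x))\subseteq\hat\tau_0(\delta_0(x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reduction}]
We use induction on $(k,\ell,|S|,|A|)$, where $(k,\ell)$ is the weight.

If $A$ is empty there is nothing to prove. If $A=\{a\}$, then both $W_A$ and
$F_A$ consist of the words $a^n$ and the element $a^\omega$, and $\epsilon$ is
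bijective. Since
$\hat\tau(a^\omega)=\tau(a)^\sharp\subseteq\check\tau(a^\omega)$, the map
$\epsilon^{-1}\delta$ is a reduction.

Let $|A|\geq2$. If the labels generate a proper subsemigroup of $S$, we replace
$S$ by it. Otherwise we try to apply Proposition~\ref{p:split}. For every choice
of $a$, the induction hypothesis applies to $\mathcal I_0$, so we only need it
to apply to $\mathcal I_1$.

If $\ell>0$, choose a letter in a finite base, and let $a$ be any other letter.
Then $\mathcal I_1$ has smaller weight. If $\tau(a)S^I\neq S$ for some $a$, use
that letter. Then $\mathcal I_1$ has no larger weight, and a smaller semigroup.
The case $S^I\tau(a)\neq S$ is the mirror image of this one, since reversal
preserves the rules and the four parameters. In the remaining case, $\ell=0$
and $\tau$ is homogeneous, and Proposition~\ref{p:base} applies.
\end{proof}

\section{Solving systems in polynomial space}\label{s:pspace}

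\begin{Thm}\label{t:pspace}
It is \PSPACE-complete to decide whether a finite system of $\omega$-term
equations, with constraints given by nondeterministic finite automata, has a
solution modulo \pv A.
\end{Thm}

The equation $x=y$ has no solution modulo \pv A exactly when $\clA(L_x)$ and
$\clA(L_y)$ are disjoint, that is, when a star-free language separates $L_x$
from $L_y$. For complementary languages, this says that $L_x$ is star-free.
That property is \PSPACE-hard for deterministic automata~\cite{CH}, which gives
the lower bound. The theorem thus has the following consequence.

\begin{Cor}
Separability by a first-order definable language is \PSPACE-complete for
languages given by nondeterministic finite automata.
\end{Cor}

For the upper bound, a nondeterministic algorithm suffices by Savitch's theorem.
Let $Q$ be the disjoint union of the state sets. Let $S=(Q\times Q)\cup\{0\}$,
where $(p,q)(q,r)=(p,r)$ and all other products are $0$. Let $\tau(a)$ consist
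of $0$ and the pairs $(p,q)$ joined by a transition reading $a$. Then
$w\in\clA(L_x)$ if and only if $\hat\tau(w)$ contains a pair formed by an
initial and a final state of the automaton for $L_x$.

We make the system elementary. We guess such a pair $s_x$ for each original
unknown, and any $s_x\in S^I$ for each new one. The question is now whether
there is a solution $\delta$ in $F_A$ with $s_x\in\hat\tau(\delta(x))$ for
all~$x$.

\subsection{Admissible labels}

Let $\mathcal P$ be the least family containing the sets $\tau(a)$ and closed
under product and $T\mapsto T^\sharp$. These are the operations of Henckell's
theorem~\cite{Hen}. By Lemma~\ref{l:labels}$(a)$, every member of $\mathcal P$
is contained in some $\hat\tau(w)$. The counting argument in the next proof is
of a kind used by Leung and by Kirsten for distance automata; see~\cite{Kir}.

\begin{Lemma}\label{l:P}
Membership in $\mathcal P$ can be tested in polynomial space.
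\end{Lemma}

\begin{proof}
Identify $T\subseteq S^I$ with the relation $\{(p,pt):p\in S^I,\ t\in T\}$. This
identification is injective and turns products into compositions. The relation
$T^\sharp$ holds between the ends of the $T$-paths of length greater than
$|S|$, so it is computable in polynomial time. For an idempotent $E$, the
condition ``$pEq$ and $qEp$'' is an equivalence on $\{p:pEp\}$. Let
$r(E)\leq|S|+1$ be its number of classes.

First, if $E$ and $F=TET'$ are idempotent, then $r(F)\leq r(E)$. Indeed, choose
a point $p$ in each class of $F$. Since $E=E^{|S|+1}$, there are $q,c,q'$ with
$p\,T\,q\,E\,c\,E\,c\,E\,q'\,T'\,p$. If the points $c$ obtained from $p_1$ and
$p_2$ lie in the same class of $E$, then $p_1Fp_2$ and $p_2Fp_1$, so $p_1=p_2$.

Second, if $T^\sharp\neq T^\omega$, then $r(T^\sharp)<r(T^\omega)$. Indeed, the
classes of both relations partition the set of points on cycles of $T$, and
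those of $T^\omega=T^j$ refine those of $T^\sharp$. Suppose that the partitions
coincide. If $c'$ follows $c$ on a cycle, then $c\,T^j\,c$ and $c'\,T^j\,c$. So
there are closed paths at $c$ of lengths $j$ and $j+1$, hence of all large
lengths. Every path of length greater than $|S|$ meets a cycle. Thus
$T^\sharp\subseteq T^n$ for all large $n$, and $T^\sharp=T^\omega$.

Every member of $\mathcal P$ has an expression in which $\sharp$ is applied only
to sets with $T^\sharp\neq T^\omega$, since $T^\omega$ is a finite power of $T$.
If such a $T$ has a factor $E=T_1^\sharp$, then
$r(T^\sharp)<r(T^\omega)\leq r(E)$. The nesting depth of $\sharp$ is therefore
at most $|S|+2$. We can guess the expression from left to right, storing one
partial product for each level of nesting.
\end{proof}

\subsection{Configurations and moves}

From now on, every alphabet carries a labelling with values in $\mathcal P$,
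always denoted $\rho$. A \emph{configuration} consists of an alphabet $C$,
equations $U=V$ or $U=V^\omega$ with $U,V\in(C\cup X)^*$, and an element
$s_x\in S^I$ for each unknown. We call $U$ and $V$ the \emph{sides}. A
\emph{solution} of the configuration is a solution $\delta$ of the equations in
$F_D$, for some labelled alphabet $D$ extending $C$, such that
$s_x\in\hat\rho(\delta(x))$ for all $x$.

Our problem is a configuration with $C=A$. Allowing extra letters does not
affect its solvability: by Lemma~\ref{l:labels}$(b)$, each extra letter $d$ can
be replaced by a $w\in F_A$ with $\rho(d)\subseteq\hat\tau(w)$.

A \emph{piece} is a pseudoword $ab$ or $a^i$, where $a,b$ are letters and
$1\leq i\leq\omega$. The \emph{label} of a piece $p$ is $\hat\rho(p)$, which
belongs to $\mathcal P$. A \emph{move} has three stages.
\begin{enumerate}[label=(\arabic*)]
\item Add new letters, and regard every letter in the equations as a piece. For
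 each unknown $x$, do one of the following. Either replace $x$ by a product of at
 most two pieces, the product of whose labels contains $s_x$; or replace $x$ by
 $hxt$, where $h,t$ are pieces, and replace $s_x$ by some $s'_x$ with
 $s_x\in\hat\rho(h)s'_x\hat\rho(t)$.
\item Merge some adjacent pieces whose product is a piece. After that, one may
 replace $V^\omega$ by the piece $a^\omega$ if $V$ is a piece $a^i$. One may also
 \emph{rotate} an equation $hU't=(hV't)^\omega$, in which $h$, $t$ and $p=th$
 are pieces, into $U'p=(V'p)^\omega$.
\item Name each occurrence of a piece by a new letter with the same label. These
 names form the new alphabet. Unequal pieces must get different names, and the
 two displayed copies of $p$ in a rotated equation must get the same name.
\end{enumerate}

\begin{Lemma}\label{l:sound}
Suppose that a move leads from $K$ to $K'$.
\begin{enumerate}
\item If $K'$ has a solution, so does $K$.
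\item Some move from $K$ to $K'$ uses only finite exponents whose bit length is
 polynomial in $|S|$ and the size of $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ Let $\delta'$ solve $K'$. Let the continuous homomorphism $\sigma$ send
each name to its piece and fix the other letters, which we may assume to be
fresh. Undo stage (1), giving a surviving unknown $x$ the value
$h\,\sigma(\delta'(x))\,t$. The constraints hold by Lemma~\ref{l:labels}. Among
the equations, only the rotated ones need comment. Let $c$ be the name of $p$,
and let $u,v$ be the values of $U',V'$ under $\delta'$. Cancelling $c$ in
$uc=(vc)^\omega$ gives $u=(vc)^\omega v$. By~\eqref{e:shift},
\[
 h\sigma(u)t=h(\sigma(v)th)^\omega\sigma(v)t=(h\sigma(v)t)^\omega .
\]

$(b)$ We change only the finite exponents $i>2^{|S|}$ introduced in stage (1).
The sequence $\rho(a)^i$ has index and period $d$ at most $2^{|S|}$. Write
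$i=i_0+dj$ with $2^{|S|}<i_0\leq2^{|S|+1}$. All labels are independent of the
values $j\in\mathbb N$. The equalities between pieces used by the move form a
system of linear equations in these values, of polynomial bit size. A linear
system that is solvable over $\mathbb N$ has a solution of bit size polynomial
in its own~\cite{Pap}.
\end{proof}

\subsection{Compressing a solution}

We use two kinds of rules for cutting words over an alphabet $D$. The
\emph{block rule} cuts between any two distinct adjacent letters. The
\emph{pair rule} of a set $L\subseteq D$ cuts between adjacent letters $b,c$
unless $b\in L$ and $c\notin L$. Fix a rule. A \emph{cell} is a nonempty word
without cuts, or a limit of such words. Every cell is a piece. We write
$u\mid v$ if the rule cuts between the last letter of $u$ and the first letter
of $v$, or if $u$ or $v$ is empty.

Fix also $N>|S|$. Introduce a letter $[p]$ with label $\hat\rho(p)$ for each
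cell $p$, except that $[a^i]$ means $[a^\omega]$ when $i\geq N$. These letters
form a finite alphabet $D'$. Let $\chi:D^*\to D'^*$ cut a word into cells and
replace each cell $p$ by $[p]$.

The first positions of the cells, and the letter assigned to each of them, are
first-order definable. By relativization, the preimage under $\chi$ of a
first-order definable language is first-order definable. Thus $\chi$ extends to
a continuous map $F_D\to F_{D'}$. The following properties are obtained from
finite words by passing to limits, using a subsequence for the third.
\begin{enumerate}[label=(C\arabic*)]
\item If $u\mid v$, then $\chi(uv)=\chi(u)\chi(v)$. If $v\mid v$, then
 $\chi(v^\omega)=\chi(v)^\omega$.
\item We have $\hat\rho(w)\subseteq\hat\rho(\chi(w))$.
\item If $w\neq1$ is not a cell and $s\in\hat\rho(w)$, then $w=hmt$, where $h,t$
 are cells, $h\mid mt$, $hm\mid t$, and
 $s\in\hat\rho(h)\hat\rho(m)\hat\rho(t)$.
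\end{enumerate}

\begin{Lemma}\label{l:compress}
Let $\delta$ be a solution of $K$ over $D$, and fix a rule on $D$. For large
enough $N$, there is a move to a configuration with a solution $\delta'$ such
that, for each surviving unknown $x$, the value $\delta'(x)$ is
$\chi(\delta(x))$ with its first and last letters deleted.
\end{Lemma}

\begin{proof}
If $\delta(x)$ is empty or a cell, substitute it for $x$. Otherwise, factor it
as $hm_xt$ by (C3), with $s=s_x$. If $m_x=1$, substitute $ht$ for $x$. If
$m_x\neq1$, substitute $hxt$, choose $s'_x\in\hat\rho(m_x)$ as required in
stage (1), and give $x$ the value $m_x$. Merge all adjacent cells that are not
separated by a cut.

Each side is now a product of cells and unknowns, whose consecutive factors are
separated by cuts, and no side begins or ends with an unknown. Take $N$ larger
than all finite exponents occurring in the move, name each cell $p$ by $[p]$,
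and put $\delta'(x)=\chi(m_x)$. The constraints hold by (C2). By (C1), $\chi$
maps the old value of each side to its value under $\delta'$. This settles the
equations $U=V$, and also the equations $U=V^\omega$ in which the value $v$ of
$V$ satisfies $v\mid v$.

Suppose that $v\mid v$ fails. If $V$ is a single cell, then the rule is the
block rule and $V=a^i$; we replace $V^\omega$ by $a^\omega$. Otherwise
$V=hV't$, and $p=th$ is a cell. By~\eqref{e:shift} and (C1),
\[
 \chi(v^\omega)=[h]\,\bigl(\delta'(V')[p]\bigr)^\omega\,\delta'(V')\,[t].
\]
This infinite pseudoword is the value of $U$ under $\delta'$. Hence $U=hU't$,
and cancelling the letters $[h]$ and $[t]$ gives
$\delta'(U')[p]=(\delta'(V')[p])^\omega$. So we rotate this equation.
\end{proof}

Repeated compression need not make a pseudoword finite. For $\omega$-words, a
suitable choice of rules does. A \emph{tower} over $D$ is a sequence
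$\mathbf q=(q_1,\dots,q_r)$ of nonempty pseudowords such that each $q_i$ lies in
the monoid generated by $D$ and $q_1^\omega,\dots,q_{i-1}^\omega$. Let
$M(\mathbf q)$ be the monoid generated by $D$ and all the $q_i^\omega$. Every
finite set of $\omega$-words lies in some $M(\mathbf q)$. Since
$q^\omega=qq^\omega=q^\omega q$, induction on $r$ shows that $M(\mathbf q)$ is
closed under deleting the first or the last letter. The \emph{height} of
$\mathbf q$ is $(r,|q_1|)$, or $(0,0)$ if $r=0$.

\begin{Lemma}\label{l:tower}
For every tower $\mathbf q$, every rule and every $N>|S|$, there is a tower
$\mathbf q'$ over $D'$, of no greater height, with
$\chi(M(\mathbf q))\subseteq M(\mathbf q')$. If $r>0$, there is a rule for which
the height decreases, whatever $N$ is.
\end{Lemma}

\begin{proof}
For any tower $\mathbf q'$, the set $H=\chi^{-1}(M(\mathbf q'))$ contains all
cells and is a monoid. Indeed, let $u,v\in H$ be nonempty. Write $u=u't$ and
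$v=hv'$, with cells $t,h$ such that $u'\mid t$ and $h\mid v'$. Then $u',v'\in H$,
by deleting a letter from $\chi(u)$ and from $\chi(v)$. Moreover,
$\chi(uv)=\chi(u')\chi(th)\chi(v')$, where $\chi(th)$ is a finite word.

Start with the empty tower $\mathbf q'$, and treat $q=q_1,\dots,q_r$ in turn. At
each step $q\in H$, and we arrange that $q^\omega\in H$. If $q\mid q$, append
$\chi(q)$ to $\mathbf q'$. If not, and $q$ is a cell, then $q^\omega$ is a cell,
and we append nothing. In the remaining case, write $q=hv$, where $h$ is a cell,
$v\neq1$ and $h\mid v$. Then $v$ and $vh$ lie in $H$, and $vh\mid vh$. Append
$\chi(vh)$, and use $q^\omega=h(vh)^\omega v$.

As $\chi$ does not lengthen words, the height does not increase. If $q_1$ is a
power of a letter, the block rule appends nothing for it. Otherwise $q_1$ has a
factor $bc$ with $b\neq c$, and the pair rule of $\{b\}$ appends a word shorter
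than $q_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pspace}]
Let $n$ be the number of sides plus the number of occurrences of unknowns in the
initial configuration. Moves do not increase this quantity. Let $\lambda$ be the
current number of occurrences of letters in the equations, and $\lambda_0$ its
initial value.

The algorithm guesses moves with exponents bounded as in
Lemma~\ref{l:sound}$(b)$, subject to $\lambda\leq\max\{\lambda_0,23n\}+6n$. It
tests the labels of new letters by Lemma~\ref{l:P}, and computes powers of labels
by repeated squaring. It accepts when no unknown is left and the equations are
true. It uses polynomial space, and it is sound by Lemma~\ref{l:sound}$(a)$.

Suppose that the initial configuration has a solution. By
Theorem~\ref{t:reduction} and Lemma~\ref{l:labels}$(c)$, it has one in
$\omega$-words, and so one with values in some $M(\mathbf q)$. We follow this
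solution through moves given by Lemma~\ref{l:compress}. Each of them increases
$\lambda$ by at most $2n$. We group them in rounds of three.

The first move of a round uses the block rule. After it, adjacent letters in a
side are distinct, and there are at least $\lambda-n$ adjacent pairs of letters.
For a uniformly random set $L$, the pair rule of $L$ merges each of these pairs
with probability $1/4$. We can therefore choose the second move so that it leaves
at most $\lambda+2n-(\lambda-n)/4$ letters. The third move uses a rule that
lowers the height of the tower, or any rule if the tower is empty.

A round that starts with $\lambda$ letters ends with at most
$(3\lambda+23n)/4$, so the bound on $\lambda$ is respected throughout. By
Lemma~\ref{l:tower}, the values of the unknowns remain in the monoid of a tower,
which is empty after finitely many rounds. From then on the values are finite
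words, and every move shortens each of them or removes the unknown. We thus reach
a solvable configuration without unknowns. By Lemma~\ref{l:sound}$(b)$, the
algorithm can follow this sequence of configurations, and it accepts.
\end{proof}

The moves do not preserve inequations when they are undone. We leave open
whether the solvability of constrained systems remains decidable when
inequations are allowed.

\end{document}
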